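# ON SERRE'S PROBLEM FOR PREPROJECTIVE ALGEBRAS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and notations.

Varagnolo and Vasserot proved in [VV, Theorem 1] that the quiver varieties of a finite group $\Gamma\subset SL_2(\mathbb C)$ parametrize framed $\Gamma$-equivariant torsion free sheaves on $\mathbb P^2$. On the affine plane, an equivariant vector bundle amounts to a projective module over the preprojective algebra. Baranovsky, Ginzburg and Kuznetsov [BGK] deformed this picture and classified the projective modules of rank one, for extended Dynkin quivers and generic parameters. For the Weyl algebra this classification is due to [CH], [BW], and the projective modules of higher rank are free [W], [St].

We study projective modules of all ranks, for all quivers and all parameters. We prove that each of them is a direct sum of pairwise *orthogonal* modules attached to points of quiver varieties. The decomposition is unique for the cyclic quiver and for quivers with a loop at each vertex, so that in these cases the classification is complete. We also solve Serre's problem: all projective modules over a preprojective algebra are standard if and only if the quiver is not wild. In particular, every $\Gamma$-equivariant algebraic vector bundle on $\mathbb C^2$ is trivial. This is Seshadri's theorem [Se] for the trivial group. It is known for abelian groups [MMP], and it fails for dihedral reflection groups [MP].

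Fix a finite connected quiver $Q$ with vertex set $I$. Loops and multiple edges are allowed. Let $H$ be the set of arrows of its double, and let $\bar h$ be the reverse of $h\in H$. Put $\varepsilon(h)=1$ if $h$ is an arrow of $Q$, and $\varepsilon(h)=-1$ otherwise. Put $S=\bigoplus_{k\in I}\mathbb Ce_k$ and $L=\mathbb CH$, and let $F$ be the path algebra of the double. Given $\lambda\in S$, set
$$\mu=\sum_{h\in H}\varepsilon(h)\,h\bar h,\qquad \theta=\mu-\lambda,\qquad A=F/F\theta F,\qquad \Pi=F/F\mu F.$$
The **preprojective algebra** $\Pi$ is graded by path length, and the **deformed preprojective algebra** $A$ of [CBH] is filtered by it.

Unadorned tensor products are over $S$. Projective modules are finitely generated left modules, and those of the form $A\otimes W$ are called **standard**. The Cartan matrix $C$ has entries $2\delta_{kl}-\dim e_kLe_l$, and $(\epsilon_k)$ is the canonical basis of $\mathbb Z^I$. A **leaf** is a vertex which is the source of exactly one arrow of $H$. The quiver is **wild** if it is neither Dynkin nor extended Dynkin. Except in Theorem 3 we assume that $Q$ is not Dynkin.

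Section 2 gives a version of [VV, Theorem 1] which does not require $A$ to be noetherian. The envelopes used there are modelled on those of [BC], [E]; see also [BCE]. The main results are stated in Section 3 and proved in Sections 4 and 5. Section 4 uses elementary modifications at infinity in the manner of Langton [La], and the thin vertices of Section 4.3 are a form of the mono-orbits of [Lu]. Section 5 adapts the cancellation methods of [B], [MS], [ST].

## 2. Quiver varieties and lattices.

**2.1.** We use the following known facts.

(a) We have $\operatorname{gr}A=\Pi$, and the standard complex
$$0\to A\otimes A\to A\otimes L\otimes A\to A\otimes A\to A\to0$$
is a self-dual bimodule resolution [CBK, Section 2]. Thus $A$ has global dimension at most 2. For any finite dimensional module $M$,
$$\operatorname{Hom}_A(M,A)=\operatorname{Ext}^1_A(M,A)=0,\qquad \operatorname{Ext}^2_A(M,A)\simeq M^*.\tag{2.1}$$

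(b) In particular, for $n\ge0$ the maps $p\mapsto\sum\varepsilon(h)\,h\otimes\bar hp$ and $h\otimes p\mapsto hp$ give an exact sequence
$$0\to\Pi_{n-1}\to L\otimes\Pi_n\to\Pi_{n+1}\to0,\tag{2.2}$$
and there is a similar sequence on the other side. For a $\Pi$-module $N$, the space $\operatorname{Tor}_2^\Pi(S,N)$ is $\{x\in N\mid Lx=0\}$. If $N$ is finite dimensional with dimension vector $d$, the Euler characteristic of $\operatorname{Tor}^\Pi_*(S,N)$ is $Cd$.

(c) The algebra $\Pi$ is left and right graded coherent.

Claim (c) is known for acyclic quivers without Dynkin components, graded by the number of reversed arrows; see [M] and [HIO, Section 4]. To reduce to that case, let $Q'$ have vertex set $I\times\{0,1\}$ and one arrow $(k,0)\to(l,1)$ for each $h:k\to l$ in $H$. Its graph covers that of $Q$, so it has no Dynkin component. On a graded $\Pi$-module, use $h$ in even degrees and $\varepsilon(h)\bar h$ in odd degrees. This identifies graded $\Pi$-modules with graded modules over the preprojective algebra of $Q'$.

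**2.2.** A graded $\Pi$-module $N$ is **admissible** if it is a submodule of finite codimension in a graded projective module $\overline N$. Write $N^\vee=\operatorname{Hom}_\Pi(N,\Pi)$. By (2.1) we have $\overline N=N^{\vee\vee}$, so $\overline N$ is functorial in $N$. Also by (2.1), the **defect** $\delta(N)=\dim\overline N/N$ equals $\dim\operatorname{Ext}^1_\Pi(N,\Pi)$. An admissible module is finitely generated and has no nonzero finite dimensional submodule.

**Lemma 1.** *(i) A finitely generated graded submodule of a graded projective module is admissible.*

*(ii) Let $0\to N'\to N\to N''\to0$ be exact, with $N'$ and $N''$ admissible. Then $N$ is admissible and $\delta(N)\le\delta(N')+\delta(N'')$. If equality holds, then $0\to\overline{N'}\to\overline N\to\overline{N''}\to0$ is exact.*

*Proof:* We first show that $\operatorname{Ext}^2(T,\Pi)$ is finite dimensional for any finitely presented graded module $T$. By coherence $\operatorname{Tor}_2(S,T)$ is finite dimensional. By (b) it follows that $\operatorname{Tor}_2(S,T_{\ge m})=0$ for large $m$. Then $T_{\ge m}$ has projective dimension at most 1, so $\operatorname{Ext}^2(T,\Pi)$ is a quotient of $\operatorname{Ext}^2(T/T_{\ge m},\Pi)$. The same argument applies to right modules.

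Let $N$ be as in (i). It has a finite presentation $G_1\to G_0$, which gives an exact sequence
$$0\to N^\vee\to G_0^\vee\to G_1^\vee\to T\to0.$$
By (a) and (c), the module $N^\vee$ is projective. The map $N\to N^{\vee\vee}$ is injective, with cokernel $\operatorname{Ext}^2(T,\Pi)$. This proves (i).

For (ii), iterate the injection $\Pi\to\Pi\otimes L$ of (b) to embed $N'$ in a projective module $G$ generated in very negative degrees. Since $\operatorname{Ext}^1(N'',\Pi)$ is finite dimensional, the degree 0 part of $\operatorname{Ext}^1(N'',G)$ vanishes. So the map $N'\to G$ extends to $N$. Then $N$ embeds in $G\oplus\overline{N''}$, and it is admissible by (i). The long exact sequence of $\operatorname{Ext}(-,\Pi)$ gives the inequality. In case of equality it shows that $0\to N''^\vee\to N^\vee\to N'^\vee\to0$ is exact. This sequence splits, and we dualize it. ∎

A **lattice** on an $A$-module $P$ is an increasing exhaustive filtration $E=(E_n)$, zero for $n\ll0$ and compatible with the filtration of $A$, such that $\operatorname{gr}E$ is admissible. Its **boundary** is $\overline E=\overline{\operatorname{gr}E}$, and its defect is $\delta(E)=\delta(\operatorname{gr}E)$. Lattices play the role of extensions of a sheaf across the line at infinity. Since $\operatorname{gr}E$ is finitely generated, an $A$-linear map between modules with lattices raises the filtration degree by a bounded amount.

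By (a), the Rees algebra of $A$ is $\widetilde A=F[z]/(\mu-\lambda z^2)$.

**Lemma 2.** *Every projective $A$-module has a lattice.*

*Proof:* Write $P$ as the kernel of an idempotent endomorphism $\varphi$ of $A^m$, and give $P$ the induced filtration. By Lemma 1(i) it suffices to prove that $\operatorname{gr}P$ is finitely generated.

Choose $c\ge0$ with $\varphi(A^m_{\le n})\subset A^m_{\le n+c}$ for all $n$, and put $B=\widetilde A/z^{c+1}\widetilde A$. By (c), $\Pi=B/zB$ is a graded coherent $B$-module. Since $B$ is an iterated extension of shifts of $\Pi$, it is graded coherent. Therefore the map of free $B$-modules
$$\bigoplus_n A^m_{\le n}/A^m_{\le n-c-1}\longrightarrow\bigoplus_nA^m_{\le n+c}/A^m_{\le n-1}$$
induced by $\varphi$ has a finitely generated kernel. If $u\in A^m_{\le n}$ and $\varphi(u)\in A^m_{\le n-1}$, then $u-\varphi(u)$ lies in $P$ and has the same symbol of degree $n$ as $u$. So the image of this kernel in $\Pi^m$ is $\operatorname{gr}P$. ∎

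**2.3.** A **datum** $\xi=(W,V,i,j)$ consists of a finite dimensional $S$-module $W$, a finite dimensional $F$-module $V$, and $S$-linear maps $i:W\to V$ and $j:V\to W$, such that $\theta$ acts on $V$ as $ij$. Let $w,v\in\mathbb N^I$ be the dimension vectors of $W,V$. A morphism of data is a pair of an $S$-linear map $W\to W'$ and an $F$-linear map $V\to V'$, commuting with $i$ and $j$.

The datum is **costable** if $i(W)$ generates $V$, and **stable** if $\operatorname{Ker}j$ contains no nonzero $F$-submodule. It is **regular** if it is both. For fixed $V$ and $W$, the regular data modulo $GL_S(V)$ form the regular stratum of Nakajima's affine quiver variety [N].

Let $\xi$ be costable, and let $u\mapsto\bar u$ be the surjection $F\otimes W\to V$ induced by $i$. Put
$$r(u)=\theta u-1\otimes j(\bar u),\qquad u\in F\otimes W.$$
Let $\mathcal R$ be the $F$-submodule generated by all the $r(u)$. It maps to zero in $V$. Set
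$$\widehat P_\xi=(F\otimes W)/\mathcal R,\qquad P_\xi=\operatorname{Ker}(\widehat P_\xi\to V).$$
Then $\theta$ kills $P_\xi$, so $P_\xi$ is an $A$-module. Filter $\widehat P_\xi$ by path length, and let $E_\xi$ be the induced filtration of $P_\xi$. Consider also the monad
$$A\otimes V\xrightarrow{\ \sigma\ }A\otimes\bigl((L\otimes V)\oplus W\bigr)\xrightarrow{\ \tau\ }A\otimes V.\tag{2.3}$$
For $x\in V$ and $y\in W$, its maps are given by
$$\sigma(1\otimes x)=\sum_h\varepsilon(h)\bigl(h\otimes\bar h\otimes x+1\otimes h\otimes\bar hx\bigr)-1\otimes jx,$$
$$\tau(1\otimes h\otimes x)=h\otimes x-1\otimes hx,\qquad\tau(1\otimes y)=-1\otimes iy.$$

**Lemma 3.** *Let $\xi$ be costable.*

*(i) We have $\operatorname{gr}\widehat P_\xi=\Pi\otimes W$. Thus $E_\xi$ is a lattice with boundary $\Pi\otimes W$ and defect $\dim V$. The functor $\xi\mapsto P_\xi$ preserves short exact sequences.*

*(ii) The module $P_\xi$ is the middle cohomology of (2.3).*

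*(iii) If $\xi$ is regular, then $\tau$ is split surjective and $\sigma$ is split injective. Thus $P_\xi$ is projective, and its class in $K_0(A)$ is $\sum_k(w-Cv)_k[Ae_k]$.*

*Proof:* Let $D$ be a graded $S$-bimodule complement of $J=F\mu F$ in $F$. The map $F\otimes D\to J$, $f\otimes d\mapsto f\mu d$, is surjective by induction on the degree. By (2.2) the matrix Hilbert series satisfy $h_\Pi^{-1}=h_F^{-1}+t^2$, that is, $h_F-h_\Pi=t^2h_Fh_\Pi$. So the map is bijective.

Hence the submodule $\mathcal R_0$ generated by $r(D\otimes W)$ satisfies $\operatorname{gr}\mathcal R_0=J\otimes W$, and $F\otimes W=(D\otimes W)\oplus\mathcal R_0$. For $u\in\mathcal R_0$ we have $r(u)=\theta u\in\mathcal R_0$. Thus $\mathcal R=\mathcal R_0$, which gives the first claim of (i). It follows that $\xi\mapsto\widehat P_\xi$ is exact, and so is $\xi\mapsto P_\xi$ by the snake lemma.

Let $\sigma_F,\tau_F$ be the maps given by the same formulas over $F$. A direct computation gives $\tau_F\sigma_F(1\otimes x)=\theta\otimes x$. The sequence $0\to F\otimes L\otimes V\to F\otimes V\to V\to0$ is exact. Therefore $\tau_F$ is split surjective, and the projection to $F\otimes W$ identifies $\operatorname{Ker}\tau_F$ with $K=\operatorname{Ker}(F\otimes W\to V)$. Thus $\operatorname{Ker}\tau=K/F\theta K$, and $P_\xi$ is its quotient by the submodule generated by the classes of the $r(u)$.

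Given $u$, there is an element $s$ with $\tau_F(s)=1\otimes\bar u$ whose component in $F\otimes W$ is $-u$. Then $\sigma_F(1\otimes\bar u)-\theta s$ lies in $\operatorname{Ker}\tau_F$ and projects to $r(u)$. So the class of $r(u)$ is $\sigma(1\otimes\bar u)$. This proves (ii).

The cokernel of the $A$-dual of $\sigma$ is $\bigl(V^*/j^*(W^*)F\bigr)\otimes_FA$. It vanishes if $\xi$ is stable, and (iii) follows. ∎

**Theorem 1.** *The functor $\xi\mapsto(P_\xi,E_\xi)$ is an equivalence from costable data to the category of $A$-modules with a lattice whose boundary is generated in degree 0, the morphisms being the filtered maps. The module $P_\xi$ is projective if and only if $\xi$ is regular.*

*Proof:* Let $E$ be a lattice on $P$ with boundary $G=\Pi\otimes W$. An **envelope** of $E$ is a filtered $F$-module $\widehat P\supset P$, inducing $E$ on $P$, such that
$$\widehat P_{-1}=0,\qquad\operatorname{gr}\widehat P=G,\qquad\theta\widehat P\subset\widehat P_0.$$
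For instance, $\widehat P_\xi$ is an envelope of $E_\xi$.

Conversely, an envelope gives a costable datum $\xi$ with $W=\widehat P_0$ and $V=\widehat P/P$, the map $j$ being induced by $\theta$. By Lemma 3(i) the natural map $\widehat P_\xi\to\widehat P$ is a filtered isomorphism. So for the first claim it suffices to prove that envelopes exist, and that filtered maps extend uniquely to them.

1\. Let $P'$ be a filtered $F$-module with $P'_{-1}=0$ and $\theta P'\subset P'_0$. Then
$$T(P')=\bigoplus_{n\ge-2}P'/P'_n$$
is a graded $\widetilde A$-module, on which $z$ acts by the projections.

We construct a graded $\widetilde A$-module $T=\bigoplus_{n\ge-2}T_n$, equal to $T(P)$ in large degrees, with exact sequences
$$0\to G_{n+1}\to T_n\xrightarrow{\ z\ }T_{n+1}\to0\tag{2.4}$$
compatible with the action of $L$. In large degrees $T(P)$ has this property. Suppose that $T_{\ge n}$ is defined, with $n\ge-1$. Let $T_{n-1}$ be the space of pairs $(t,\varphi)\in T_n\times\operatorname{Hom}_S(L,T_n)$ such that
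$$z\varphi(h)=ht\quad(h\in H),\qquad\sum_h\varepsilon(h)\,h\varphi(\bar h)=\lambda zt.$$
Put $z(t,\varphi)=t$, $h(t,\varphi)=\varphi(h)$ and $e_k(t,\varphi)=(e_kt,\varphi(\,\cdot\,e_k))$. The relations of $\widetilde A$ hold by construction.

By (2.2), the kernel of $z$ on $T_{n-1}$ is $G_n$. To see that $z$ is onto, take $t\in T_n$ and choose $\varphi$ satisfying the first equation. The error in the second equation is killed by $z$, so it lies in $G_{n+2}=LG_{n+1}$. We remove it by adding to $\varphi$ a map with values in $G_{n+1}$. This completes the induction.

2\. Put $\widehat P=T_{-1}$ and $\widehat P_n=\operatorname{Ker}z^{n+1}$. The map $z:T_{-2}\to T_{-1}$ is bijective, and we let $h\in H$ act on $\widehat P$ as $hz^{-1}$. By (2.4) we get a filtered $F$-module with $\operatorname{gr}\widehat P=G$. The relation $\mu=\lambda z^2$ on $T_{-2}$ gives $\theta\widehat P\subset\widehat P_0$, and we have $T=T(\widehat P)$.

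By the definition of $T_{n-1}$, a morphism $T(P')\to T$ given in large degrees extends uniquely to all degrees. So it comes from a unique filtered $F$-linear map $P'\to\widehat P$.

Taking $P'=P$ we get a map $P\to\widehat P$. Its symbol agrees with the inclusion $\operatorname{gr}E\subset G$ in large degrees, hence in all degrees, because $G$ has no nonzero finite dimensional submodule. Thus $\widehat P$ is an envelope. In the same way, any other envelope maps isomorphically to $\widehat P$, and filtered maps extend uniquely.

3\. If $\xi$ is regular, then $P_\xi$ is projective by Lemma 3. Conversely, suppose that $P_\xi$ is projective, and let $V'\subset\operatorname{Ker}j$ be a submodule. Its preimage in $\widehat P_\xi$ is an $A$-module extension of $V'$ by $P_\xi$, which splits by (2.1). But $\widehat P_\xi$ has no nonzero finite dimensional submodule, since its associated graded module has none. So $V'=0$. ∎

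## 3. Projective modules.

**3.1.** Let $\xi_1,\xi_2$ be costable data, and write $B_1,B_2$ for the actions of $L$ on $V_1,V_2$. As in [N] and [VV, Section 3.2], consider the complex
$$\operatorname{Hom}_S(V_2,V_1)\xrightarrow{\ \alpha\ }\begin{matrix}\operatorname{Hom}_S(L\otimes V_2,V_1)\\ \oplus\ \operatorname{Hom}_S(W_2,V_1)\\ \oplus\ \operatorname{Hom}_S(V_2,W_1)\end{matrix}\xrightarrow{\ \beta\ }\operatorname{Hom}_S(V_2,V_1),\tag{3.1}$$
where
$$\alpha(f)=(B_1f-fB_2,\ -fi_2,\ j_1f),$$
$$\beta(g,i,j)=\sum_h\varepsilon(h)(B_{1,h}\,g_{\bar h}+g_hB_{2,\bar h})-i_1j-ij_2.$$
The kernel of $\beta$ is the space of block upper triangular data with diagonal blocks $\xi_1,\xi_2$.

The map $\alpha$ is injective by costability. Up to signs, the transpose of $\beta$ is the map $\alpha$ for the pair $\xi_2,\xi_1$, so $\beta$ is surjective. Thus the middle cohomology has dimension
$$d(\xi_1,\xi_2)=w_1\cdot v_2+w_2\cdot v_1-v_1\cdot Cv_2\ \ge0.$$
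We say that $\xi_1$ and $\xi_2$ are **orthogonal** if $d(\xi_1,\xi_2)=0$. This depends only on the dimension vectors.

**Lemma 4.** *Two orthogonal regular data with the same $W$ are isomorphic.*

*Proof:* The element $(0,-i_1,j_2)$ is a cocycle, so it equals $\alpha(f)$ for some $f$. Then $(1,f)$ is a morphism $\xi_2\to\xi_1$. It is surjective by costability and injective by stability. ∎

**3.2.** Let $\mathcal X$ be the set of isomorphism classes of regular data with $\dim W=1$. It is the disjoint union of the regular strata of the quiver varieties with $w=\epsilon_a$, over all $a\in I$ and $v\in\mathbb N^I$. The point with $v=0$ and $w=\epsilon_a$ gives the module $Ae_a$. An **orthogonal family** is an unordered list $\xi_1,\dots,\xi_r$ of elements of $\mathcal X$, with repetitions allowed, such that $d(\xi_k,\xi_l)=0$ for $k\ne l$.

**Theorem 2.** *Let $\lambda$ be arbitrary.*

*(i) Every projective $A$-module is isomorphic to $P_{\xi_1}\oplus\dots\oplus P_{\xi_r}$ for some orthogonal family.*

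*(ii) If $Q$ has no leaf, then $\xi\mapsto P_\xi$ is a bijection from $\mathcal X$ onto the set of isomorphism classes of all indecomposable projective $A$-modules.*

*(iii) If $Q$ is a cycle, or has a loop at each vertex, then the family in (i) is unique. Thus isomorphism classes of projective $A$-modules are in bijection with orthogonal families.*

For the quiver with one vertex and $g\ge1$ loops we have $d(\xi_1,\xi_2)=v_1+v_2+(2g-2)v_1v_2$ on $\mathcal X$. This vanishes only if $v_1=v_2=0$. With Lemma 3(iii) we obtain the following extension of the theorem of Webber and Stafford.

**Corollary.** *Let $A=\mathbb C\langle x_1,y_1,\dots,x_g,y_g\rangle/\bigl(\sum_k[x_k,y_k]-\lambda\bigr)$. The direct sum of any two nonzero projective $A$-modules is free. The non-free projective modules are the $P_\xi$ with $\xi\in\mathcal X$ and $v\ge1$. They are pairwise non-isomorphic, indecomposable, and stably free of rank $1+(2g-2)v$.*

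**3.3.** For $\lambda=0$ we have the following dichotomy.

**Theorem 3.** *Let $Q$ be any finite connected quiver. All projective $\Pi$-modules are standard if and only if $Q$ is Dynkin or extended Dynkin. For every finite subgroup $\Gamma\subset SL_2(\mathbb C)$, every $\Gamma$-equivariant algebraic vector bundle on $\mathbb C^2$ is isomorphic to $\mathbb C^2\times W$ for some $\Gamma$-module $W$.*

**Remarks.** 1. Parts (ii) and (iii) of Theorem 2 do not hold for all quivers. For $\widetilde D_4$ and $\lambda=0$, the smooth points of the Kleinian singularity give elements of $\mathcal X$ with $v\ne0$, framed at the central vertex. The corresponding modules are standard by Theorem 3.

2\. Outside Theorem 2(iii) and the non-wild case of Theorem 3, the classification is incomplete. We describe all projective modules, but we do not determine all isomorphisms between direct sums.

## 4. Proof of Theorem 2.

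**4.1.** A lattice on a projective module $P$ is **minimal** if its defect is the least possible among lattices on $P$. Minimal lattices exist by Lemma 2. The next lemma is the main step.

**Lemma 5.** *Let $E$ be a minimal lattice on $P$, and let $\overline E=X\oplus Y$ be a decomposition into graded submodules. There is a filtered idempotent $\pi\in\operatorname{End}_A(P)$ whose symbol is the projection onto $X$ along $Y$.*

*Proof:* 1. Put $N=\operatorname{gr}E$, $N_X=N\cap X$ and $N_Y=N/N_X\subset Y$. The modules $N_X$ and $N_Y$ are admissible, and $\delta(N_X)+\delta(N_Y)=\delta(N)$.

Let $E^1_n\subset E_n$ be the preimage of $(N_X)_n$. Then $E^1$ is a filtration of the $A$-module $P$. The inclusions $E^1_{n-1}\subset E_{n-1}\subset E^1_n$ give an exact sequence
$$0\to N_Y(-1)\to\operatorname{gr}E^1\to N_X\to0,$$
where $(-1)$ raises degrees by one. By Lemma 1(ii), $E^1$ is a lattice and $\delta(E^1)\le\delta(E)$. By minimality equality holds. Thus $E^1$ is minimal, and
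$$\overline{E^1}=X^1\oplus Y(-1),$$
where the natural map $\overline{E^1}\to\overline E$ kills $Y(-1)$ and sends $X^1$ isomorphically onto $X$.

Repeating the construction, we obtain minimal lattices $E\supset E^1\supset E^2\supset\cdots$ with $\overline{E^m}=X^m\oplus Y(-m)$, where $X^m$ maps isomorphically onto $X$.

2\. Put $P'_n=\bigcap_mE^m_n$ and $P'=\bigcup_nP'_n$. Then $P'$ is a filtered submodule of $P$. Fix $n$. Since $E_n$ is finite dimensional, for large $m$ we have $P'_l=E^m_l$ for all $l\le n$. For large $m$, the module $Y(-m)$ also vanishes in degrees $\le n$.

So in degrees $\le n$ the map $\operatorname{gr}P'\to N$ is injective, and its image is a subspace of $X_{\le n}$ of codimension at most $\delta(E)$. As $n$ is arbitrary, $\operatorname{gr}P'$ is a submodule of finite codimension in $X$.

Exchanging $X$ and $Y$ gives a submodule $P''$ with $\operatorname{gr}P''$ of finite codimension in $Y$. Hence the map $P'\oplus P''\to P$ is injective, with finite dimensional cokernel.

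3\. Since $P$ is projective, (2.1) shows that the restriction map
$$\operatorname{End}_A(P)\to\operatorname{Hom}_A(P'\oplus P'',P)$$
is bijective. So the projection onto $P'$ extends to an idempotent $\pi$ of $P$.

Let $c\ge0$ be the least integer with $\pi(E_n)\subset E_{n+c}$ for all $n$. If $c>0$, the symbol of degree $c$ of $\pi$ is a nonzero map $N\to N$ which kills $\operatorname{gr}P'\oplus\operatorname{gr}P''$. Its image is then a nonzero finite dimensional submodule of $N$, which is impossible. So $\pi$ is filtered. Its symbol agrees with the projection onto $X$ on a submodule of finite codimension, hence everywhere. ∎

**4.2.** We prove part (i). Let $E$ be a minimal lattice on $P$. Direct summands and shifts of minimal lattices are minimal. By Lemma 5, $E$ is a direct sum of lattices with indecomposable boundaries. Shift each of them so that its boundary is generated in degree 0; this does not change the defect. By Theorem 1 we may assume that
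$$E=E_{\xi_1}\oplus\dots\oplus E_{\xi_r},\qquad\xi_k\in\mathcal X.$$
It remains to prove that any two of the $\xi_k$, say $\xi_1$ and $\xi_2$, are orthogonal.

A cocycle of (3.1) defines a costable datum $\xi$ on $W_1\oplus W_2$ and $V_1\oplus V_2$, which is an extension of $\xi_2$ by $\xi_1$. By Lemma 3(i), $P_\xi$ is an extension of $P_{\xi_2}$ by $P_{\xi_1}$. Since $P_{\xi_2}$ is projective, we have $P_\xi\simeq P_{\xi_1}\oplus P_{\xi_2}$. The lattice $E_\xi$ has the same defect as $E_{\xi_1}\oplus E_{\xi_2}$, so it is minimal.

By Lemma 5 and Theorem 1, the projection onto $W_1$ along $W_2$ is part of an endomorphism of $\xi$. By costability this endomorphism maps $V_1\oplus V_2$ into $V_1$ and is the identity on $V_1$. Let $f:V_2\to V_1$ be its other component. The conditions for a morphism say exactly that the cocycle equals $\alpha(f)$. Thus $d(\xi_1,\xi_2)=0$. ∎

**4.3.** A vertex $a$ is **thin** if every nonzero homogeneous homomorphism $\Pi e_a\to\Pi$ is injective.

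**Lemma 6.** *There is a thin vertex. If $Q$ has no leaf, every vertex is thin.*

*Proof:* Suppose that a homogeneous map $\Pi e_a\to\Pi$ has kernel $K\ne0$ and image $N\ne0$. By Section 2.1 and Lemma 1, $K$ is projective and $N$ is admissible. We get an exact sequence
$$0\to K\to\Pi e_a\to\overline N\to M\to0,$$
with $M$ finite dimensional, of dimension vector $d$. Taking Euler characteristics of $\operatorname{Tor}^\Pi_*(S,-)$ gives
$$\epsilon_a=p+q-Cd,\qquad p,q\in\mathbb N^I\setminus\{0\}.$$
Hence any positive vector $\rho\in\mathbb R^I$ with $C\rho\le0$ satisfies $\rho_a\ge2\min_k\rho_k$.

As $Q$ is not Dynkin, the Perron–Frobenius vector of the adjacency matrix satisfies $C\rho\le0$. So a vertex where this vector is smallest is thin. If there is no leaf, we may take $\rho=(1,\dots,1)$. ∎

**Lemma 7.** *Let $\xi\in\mathcal X$ have $w=\epsilon_a$, with $a$ thin. Every lattice on $P_\xi$ is a shift of $E_\xi$. The module $P_\xi$ is indecomposable. If $\xi'$ is any costable datum with $P_{\xi'}\simeq P_\xi$, then $\xi'\simeq\xi$.*

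*Proof:* Let $E$ be a lattice on $P_\xi$. After a shift we may assume that $E_\xi\subset E$ and that the induced map $\operatorname{gr}E_\xi\to\operatorname{gr}E$ is nonzero. This map extends to a nonzero map $\Pi e_a\to\overline E$, which is injective because $a$ is thin. Therefore $E=E_\xi$.

If $P_\xi$ were decomposable, Lemma 2 would give a lattice on it with decomposable boundary, a contradiction. The last claim follows from Theorem 1. ∎

Part (ii) follows from part (i) and Lemmas 6 and 7.

**4.4.** We prove part (iii) for the cycle with vertex set $I=\{0,\dots,n-1\}$, $n\ge1$. Let $b_1,\dots,b_n$ be the canonical basis of $\mathbb Z^n$. Put $b_0=b_n$, $\alpha_k=b_k-b_{k+1}$ and $\mathbf 1=b_1+\dots+b_n$. The entries of $C$ are the scalar products $\alpha_k\cdot\alpha_l$. For $\xi\in\mathcal X$ with $w=\epsilon_a$, set
$$\gamma=b_1+\dots+b_a-\sum_kv_k\alpha_k.$$
The coordinates of $\gamma$ add up to $a$. For two elements $\xi,\xi'$ of $\mathcal X$ one computes
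$$\gamma\cdot\gamma'=\min(a,a')+v_0+v'_0-d(\xi,\xi').$$
It follows that
$$2d(\xi,\xi')=d(\xi,\xi)+d(\xi',\xi')+\bigl(|\gamma-\gamma'|^2-|a-a'|\bigr).\tag{4.1}$$
The three terms on the right are nonnegative. If $a\le a'$, the last one vanishes if and only if $\gamma'-\gamma\in\{0,1\}^n$.

Let $P=P_{\xi_1}\oplus\dots\oplus P_{\xi_r}$ for an orthogonal family, and put $s=\gamma_1+\dots+\gamma_r$. Here $\Pi$ is noetherian of finite global dimension, so Quillen's theorem [Q, Section 6, Theorem 7] gives $K_0(A)=\mathbb Z^I$. By Lemma 3(iii), the coordinates of the class of $P$ add up to $r$, and the $k$-th coordinate is $\alpha_k\cdot s$ for $k\ne0$. So $P$ determines $r$, and it determines $s$ modulo $\mathbb Z\mathbf 1$.

If $r=1$ we apply part (ii). Suppose that $r\ge2$, and order the family so that $a_1\le\dots\le a_r$. By (4.1) we have $d(\xi_k,\xi_k)=0$ for all $k$, and coordinatewise
$$\gamma_1\le\gamma_2\le\dots\le\gamma_r\le\gamma_1+\mathbf 1.$$
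Extend the sequence by $\gamma_{k+r}=\gamma_k+\mathbf 1$. Then
$$\gamma_k=\bigl\lfloor\bigl(s+(k-1)\mathbf 1\bigr)/r\bigr\rfloor\qquad(k\in\mathbb Z).$$
Adding $\mathbf 1$ to $s$ only shifts the index. So $P$ determines the unordered list of the $\gamma_k$ modulo $\mathbb Z\mathbf 1$.

Now $\gamma$ modulo $\mathbb Z\mathbf 1$ determines $a$. It also determines $v$ up to adding the same integer to all coordinates, and the equation $d(\xi,\xi)=2v_a-v\cdot Cv=0$ fixes this integer. Two elements of $\mathcal X$ with these $a$ and $v$ are orthogonal, hence equal by Lemma 4. So the family is unique. ∎

The proof shows that, for the cycle and any $\lambda$, a decomposable projective module is determined by its class in $K_0(A)$.

**4.5.** Finally, suppose that each vertex carries a loop. Then all entries of $C$ are nonpositive. If $\xi\in\mathcal X$ has $w=\epsilon_a$ and $v\ne0$, the support of $v$ is connected and contains $a$.

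Let $\xi,\xi'\in\mathcal X$ be orthogonal. Then $v_{a'}=v'_a=0$ and $v\cdot Cv'=0$. Thus no edge joins a vertex of $\operatorname{supp}v$ to a different vertex of $\operatorname{supp}v'$. The two supports are also disjoint. Indeed, a common vertex would differ from $a$, so it would be joined to another vertex of $\operatorname{supp}v$.

For a connected subset $J\subset I$ put $e_J=\sum_{k\in J}e_k$. Then $A_J=A/A(1-e_J)A$ is the deformed preprojective algebra of the full subquiver on $J$. A regular datum $\xi$ gives a regular datum $\xi_J$ for this subquiver, with
$$V_J=e_JV,\qquad W_J=e_JW\oplus\bigl(e_JL(1-e_J)\otimes V\bigr).$$
The new components of $i$ and $j$ are $h\otimes x\mapsto hx$ and $x\mapsto-\sum\varepsilon(h)\,h\otimes\bar hx$, where $h$ runs over the arrows entering $J$. Tensoring the split monad (2.3) with $A_J$ gives
$$A_J\otimes_AP_\xi\simeq P_{\xi_J}.\tag{4.2}$$

Let $(\xi_k)$ and $(\xi'_l)$ be orthogonal families which give the same module. Suppose that $v_1\ne0$, and let $J$ be its support. By the above, $(\xi_1)_J=\xi_1$ and $(\xi_k)_J=0$ for $k\ne1$. The subquiver on $J$ is not Dynkin and has no leaf. So (4.2) and Lemmas 6 and 7 give
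$$\bigoplus_l(\xi'_l)_J\simeq\xi_1.$$
As $\dim W_1=1$, there is an index $l$ with $(\xi'_l)_J\simeq\xi_1$. In particular $J\subset\operatorname{supp}v'_l$. By symmetry, $\operatorname{supp}v'_l$ is contained in the support of some $v_k$, and $k=1$ by disjointness. Thus $\operatorname{supp}v'_l=J$ and $\xi'_l\simeq\xi_1$. So the two families have the same members with $v\ne0$, each occurring once.

The remaining members give modules $Ae_k$. For each $k$, the algebra $A$ maps onto the noetherian domain $\mathbb C\langle x,y\rangle/([x,y]-\lambda_k)$, by killing the other vertices and all arrows except one loop at $k$ and its reverse. Taking ranks over these domains shows that the classes $[Ae_k]$ are linearly independent in $K_0(A)$. So the multiplicities of the $Ae_k$ agree as well. ∎

## 5. Proof of Theorem 3.

**5.1.** If $Q$ is Dynkin, then $\Pi$ is finite dimensional, and its indecomposable projective modules are the $\Pi e_k$.

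Let $Q$ be wild, and choose a thin vertex $a$. The Perron–Frobenius vector satisfies $C\rho<0$. So there is $v\in\mathbb N^I$ with $Cv\le0$ and $v_k\ge2$ for all $k$. Join a new vertex $\infty$ to $a$ by one edge. The vector $(v,1)$ lies in the fundamental region of the enlarged quiver.

By [CB, Theorems 1.2 and 8.1], a vector in the fundamental region is the dimension vector of a simple module over the preprojective algebra, except possibly in the following cases.

1. Its support is extended Dynkin.
2. Its support has a disconnecting edge with coordinate 1 at both ends.
3. Its support has a disconnecting edge with coordinate 1 at one end and an extended Dynkin quiver on the other side.

None of these occurs for $(v,1)$. A simple module of this dimension is a regular datum $\xi$ with $w=\epsilon_a$ and $v\ne0$. The standard modules are those attached to data with $V=0$. So $P_\xi$ is not standard, by Lemma 7.

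If $Q$ is extended Dynkin, then $\Pi$ is Morita equivalent to $\mathbb C[x,y]\rtimes\Gamma$, where $\Gamma$ is given by the McKay correspondence [CBH, Theorem 0.1]. The standard modules correspond to the bundles $\mathbb C^2\times W$. So it remains to prove the last claim of the theorem.

**5.2.** Put $O=\mathbb C[x,y]$ and $R=O^\Gamma$. Let $\mathfrak m\subset R$ be the ideal of the origin, and put $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. The group $\Gamma$ acts freely on $\mathbb C^2\setminus\{0\}$, with smooth quotient $U$. By descent and Hartogs' theorem, taking invariant sections is a fully faithful functor from equivariant bundles to $R$-modules. The resulting modules are locally free on $U$.

Let $\mathcal E$ be an equivariant bundle of rank $r$, with fibre $W$ at the origin. If $r=1$, a generator of $\mathcal E$ is unique up to a scalar, hence semi-invariant, and we are done.

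Assume that $r\ge2$. Put $M=(O\otimes W)^\Gamma$ and $M'=\mathcal E^\Gamma$. We must prove that $M'\simeq M$. A general element $\eta_0$ of $M^\vee=\operatorname{Hom}_R(M,R)$ has finitely many zeros on $U$. Fix such an element, and an integer $c\ge1$ with $\mathfrak m^c\subset\eta_0(M)_{\mathfrak m}$.

**Lemma 8.** *For some $n$, the module $M'$ is isomorphic to the kernel of a surjection $(\mathbf a,\eta):R^n\oplus M\to R^n$ such that $\mathbf a\equiv1\bmod\mathfrak m^c$.*

*Proof:* By averaging, choose an equivariant map $\varphi:\mathcal E\to O\otimes W$ which is the identity at the origin. By the rank one case, we may view $f=\det\varphi$ as an element of $R\setminus\mathfrak m$. Units of $R/\mathfrak m^c$ have $r$-th roots. So after multiplying $\varphi$ by an element of $R$, we have $f\equiv1\bmod\mathfrak m^c$. The module $N=M/\varphi(M')$ is killed by $f$, is supported in $U$, and has projective dimension at most 1.

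We claim that $[N]=0$ in $K_0(R)$. Every finitely generated $R$-module supported in $U$ has finite projective dimension, hence a class in $K_0(R)$. The modules $N$ and $R/fR$ have the same length at each generic point of the curve $f=0$, and $[R/fR]=0$. So $[N]$ is an integral combination of classes of points of $U$.

Given a point $p\in U$, choose an affine line $\ell\subset\mathbb C^2$ which passes through a preimage of $p$ and misses the origin. Then $\mathbb C[\ell]$ is a finitely generated $R$-module supported in $U$. The exact sequence
$$0\to\mathbb C[\ell]\to\mathbb C[\ell]\to\mathbb C_p\to0$$
gives $[\mathbb C_p]=0$, and the claim follows.

Therefore the kernel of a surjection from a finitely generated free module onto $N$ is stably free. So for some $n$ there is an exact sequence
$$0\to R^n\xrightarrow{\ \mathbf a\ }R^n\to N\to0.$$
The elements $\det\mathbf a$ and $f$ both generate the Fitting ideal of $N$, so we may assume that $\det\mathbf a=f$. The reduction of $\mathbf a$ then lies in $SL_n(R/\mathfrak m^c)$. This group is generated by elementary matrices, which lift to $R$. So we may assume that $\mathbf a\equiv1\bmod\mathfrak m^c$.

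The obstruction to lifting $M\to N$ to a map $\eta:M\to R^n$ lies in $\operatorname{Ext}^1_R(M,R^n)$. It is killed by $f$ and by a power of $\mathfrak m$, so it is zero. The map $(\mathbf a,\eta)$ is surjective, and its kernel is isomorphic to $\varphi(M')$. ∎

**Lemma 9.** *Let $(\mathbf a,\eta):R^n\oplus M\to R^n$ be surjective, with $\mathbf a\equiv1\bmod\mathfrak m^c$. Then its kernel is isomorphic to $M$.*

*Proof:* We use induction on $n$, the case $n=0$ being clear.

1\. Write the first row of the map as $(a,\zeta)$, with $a\in R$ and $\zeta\in(R^{n-1}\oplus M)^\vee$. An automorphism of the source replaces $\zeta$ by $\zeta+a\,(t,\eta')$, for any $t\in\mathfrak m^cR^{n-1}$ and $\eta'\in M^\vee$. This preserves the congruence on $\mathbf a$.

As $a$ is a unit at $\mathfrak m$, we first arrange that $\zeta|_M\equiv\eta_0\bmod\mathfrak m^{c+1}M^\vee$. We then make a general replacement with $\eta'\in\mathfrak m^{c+1}M^\vee$. The section $\zeta$ does not vanish where $a$ does, and on the rest of $U$ the allowed perturbations generate the bundle $(R^{n-1}\oplus M)^\vee$. So we may assume that the zero set $Z$ of $\zeta$ in $U$ has codimension at least $n-1+r$. Let $\mathfrak b\subset R$ be the image of $\zeta$. By Nakayama's lemma, $\mathfrak m^c\subset\mathfrak b_{\mathfrak m}$.

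2\. Suppose that $n-1+r\ge3$. Then $Z$ is empty, so $a-1\in\mathfrak m^c\subset\mathfrak b$. An automorphism of the source which changes only the first column makes $a=1$. Eliminating the first row and column leaves a surjection $R^{n-1}\oplus M\to R^{n-1}$ with isomorphic kernel. Its square block has entries $\mathbf a_{kl}-\mathbf a_{k1}\mathbf a_{1l}$ for $k,l\ge2$. It is congruent to 1, because $\mathbf a_{1l}\in\mathfrak m^c$. We conclude by induction.

3\. The remaining case is $n=1$, $r=2$. Then $Z$ is finite. View $\zeta$ as an equivariant map $O\otimes W\to O$, and write $\zeta=\det(m,\cdot)$. The element $m\in O\otimes W$ is semi-invariant, say of character $\chi$. Choose a nonzero semi-invariant $s\in O$ of character $\chi^{-1}$ which has no zero above $Z$.

The element $a$ is invertible modulo $\mathfrak b$. By the Chinese remainder theorem there is $u\in R$ such that $u\equiv1\bmod\mathfrak m^c\cap sO$, and $u^2\equiv a\bmod\mathfrak b$ locally at each point of $Z$. Then $u^2\equiv a\bmod\mathfrak b$, so we may replace $a$ by $u^2$. Our kernel is now the module of invariants of
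$$K=\{p\in O\otimes W\mid\zeta(p)\in u^2O\}.$$

The vector $sm$ and the function $u$ have no common zero. So there is $m'\in O\otimes W$ with $s\det(m,m')\equiv-1\bmod u$. By averaging we may take $m'$ of character $\chi$. Put $m''=m+um'$, and define an equivariant endomorphism of $O\otimes W$ by
$$\psi(p)=up+s\det(m'',p)\,m''.$$
The second term is a nilpotent endomorphism, so $\det\psi=u^2$. Since $\zeta(m'')=u\det(m,m')$, we have
$$\zeta\circ\psi\equiv u\bigl(1+s\det(m,m')\bigr)\zeta\equiv0\pmod{u^2}.$$
Thus the image of $\psi$ lies in $K$. As $\zeta$ is surjective modulo $u^2$, the module $K$ is locally free, and its inclusion in $O\otimes W$ has determinant $u^2$. Hence $\psi$ is an isomorphism onto $K$, and $K^\Gamma\simeq M$. ∎

Lemmas 8 and 9 give $M'\simeq M$, hence $\mathcal E\simeq O\otimes W$. This proves Theorem 3. ∎

## References.

[B] H. Bass, *Algebraic K-theory*, Benjamin, 1968.

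[BC] Yu. Berest, O. Chalykh, $A_\infty$-modules and Calogero–Moser spaces, J. Reine Angew. Math. 607 (2007).

[BCE] Yu. Berest, O. Chalykh, F. Eshmatov, Recollement of deformed preprojective algebras and the Calogero–Moser correspondence, Mosc. Math. J. 8 (2008).

[BGK] V. Baranovsky, V. Ginzburg, A. Kuznetsov, Quiver varieties and a noncommutative $\mathbb P^2$, Compositio Math. 134 (2002).

[BW] Yu. Berest, G. Wilson, Automorphisms and ideals of the Weyl algebra, Math. Ann. 318 (2000).

[CB] W. Crawley-Boevey, Geometry of the moment map for representations of quivers, Compositio Math. 126 (2001).

[CBH] W. Crawley-Boevey, M. Holland, Noncommutative deformations of Kleinian singularities, Duke Math. J. 92 (1998).

[CBK] W. Crawley-Boevey, Y. Kimura, On deformed preprojective algebras, J. Pure Appl. Algebra 226 (2022); arXiv:2108.00795.

[CH] R. Cannings, M. Holland, Right ideals of rings of differential operators, J. Algebra 167 (1994).

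[E] F. Eshmatov, DG-models of projective modules and Nakajima quiver varieties, arXiv:math/0604011.

[HIO] M. Herschend, O. Iyama, S. Oppermann, $n$-representation infinite algebras, Adv. Math. 252 (2014).

[La] S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, Ann. of Math. 101 (1975).

[Lu] F. Lukas, Infinite-dimensional modules over wild hereditary algebras, J. London Math. Soc. 44 (1991).

[M] H. Minamoto, Ampleness of two-sided tilting complexes, Int. Math. Res. Not. (2012).

[MMP] M. Masuda, L. Moser-Jauslin, T. Petrie, The equivariant Serre problem for abelian groups, Topology 35 (1996).

[MP] M. Masuda, T. Petrie, Stably trivial equivariant algebraic vector bundles, J. Amer. Math. Soc. 8 (1995).

[MS] M. P. Murthy, R. Swan, Vector bundles over affine surfaces, Invent. Math. 36 (1976).

[N] H. Nakajima, Quiver varieties and Kac–Moody algebras, Duke Math. J. 91 (1998).

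[Q] D. Quillen, Higher algebraic K-theory I, Lecture Notes in Math. 341 (1973).

[Se] C. S. Seshadri, Triviality of vector bundles over the affine space $K^2$, Proc. Nat. Acad. Sci. USA 44 (1958).

[St] J. T. Stafford, Module structure of Weyl algebras, J. London Math. Soc. 18 (1978).

[ST] R. Swan, J. Towber, A class of projective modules which are nearly free, J. Algebra 36 (1975).

[VV] M. Varagnolo, E. Vasserot, On the K-theory of the cyclic quiver variety, Int. Math. Res. Not. (1999).

[W] D. Webber, Ideals and modules of simple Noetherian hereditary rings, J. Algebra 16 (1970).
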